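\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ez}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\so}{\mathsf{o}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{An almost power-law bound for avalanches\\in the two-dimensional Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that an avalanche in the stationary Abelian sandpile on $\Z^2$ reaches distance $r$ with probability at most $\exp(-(\log r)^{1-o(1)})$. The best bound in the literature is a negative power of $\log r$. The proof uses a local height pattern that transmits topplings in one direction only. A wave changes the field of these patterns without bias, so smooth statistics of the field vary slowly during an avalanche. A multiscale argument for spanning forests shows that such statistics nevertheless locate the wave.\\
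\textbf{AMS 2020 MSC:} 60K35 (primary), 60K37, 82B20, 82C27.
\end{abstract}

\section{Introduction}

Bak, Tang and Wiesenfeld \cite{BTW} introduced the sandpile model to explain how power laws can appear without the tuning of a parameter. For their original example, the square lattice, no power-law upper bound on avalanches is known. In this article we prove a bound that comes close to one.

We first recall the model. Each vertex of $\Lambda_N=[-N,N]^2\cap\Z^2$ carries some grains. A vertex with at least four grains topples, sending one grain to each neighbour, and grains that leave $\Lambda_N$ are lost. Repeatedly adding a grain and stabilising gives a Markov chain whose stationary law $\nu_N$ is uniform on the set $\mathcal R_N$ of recurrent configurations \cite{Dhar}. These laws converge to a measure $\nu$ on $\{0,1,2,3\}^{\Z^2}$ \cite{AJ}. Now add a grain at the origin $o$. Let $R\in[0,\infty]$ be the supremum of the $\ell_\infty$-norms of the vertices that topple, with $R=0$ if there are none.

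\begin{thm}\label{main}
For every $\varepsilon\in(0,1)$, there is a constant $C$ such that, for all $r\ge1$,
\[\nu(R\ge r)\le\sup_N\nu_N(R\ge r)\le C\exp\left(-(\log r)^{1-\varepsilon}\right).\]
\end{thm}

An avalanche has $O((R+1)^4)$ topplings, so the same bound holds for the tails of its area and of its total number of topplings.

\begin{rem}
Theorem \ref{main} falls short of a power law, which remains open. The loss arises in Section \ref{sec4}, where a small fixed fraction of the observations is discarded at each of $O(\log\log r)$ scales.
\end{rem}

Let us compare this with earlier work. Avalanches on $\Z^d$ are almost surely finite for $d\ge3$ \cite{JR}, and their exponents are known for $d\ge5$ \cite{Hut}. In two dimensions the expected number of topplings at every vertex is infinite, so first moment bounds give nothing. The heuristics of \cite{PKI} suggest that $\nu(R\ge r)\approx r^{-1/2}$, and the lower bound $r^{-3/4+o(1)}$ was proved in \cite{BHJ}. Finiteness of planar avalanches was established only recently by Bou-Rabee \cite{BR}, who showed that $\nu(R\ge r)\le C(\log r)^{-a}$ for some $a>0$.

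As in \cite{BR}, we split the avalanche into the waves of \cite{IKP} and compare consecutive waves. Each wave corresponds to a two-component spanning forest, oriented towards $o$ inside the wave and towards the boundary outside it. Rather than following the wave itself, we construct a function of the heights that recognises this orientation, yet changes by only $r^{-c}$ on average from one wave to the next.

The function depends on the occurrences of one height pattern, which we call a diode. It is a directed version of the minimal patterns that Majumdar and Dhar \cite{MD} counted by modifying the graph (see also \cite{JW}). A local involution shows that a wave is as likely to create a diode as to destroy it, and this gives the slow variation.

The main work is to show that diodes carry enough information about the orientation (Proposition \ref{key}). Suppose that the forest, conditioned on the observations, were the forest of a Markov chain. Then the relevant covariance would be comparable to the quadratic variation of a bounded martingale, and so would not decay with the scale. This supposition is false, because of the conditioning on the absence of diodes. We show that it becomes true, up to a polynomially small error, after coarse graining. The induction on scales is in the spirit of \cite{BK}, and the contraction behind it is a form of the irrelevance of quartic terms in fermionic renormalisation.

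Section \ref{sec2} introduces networks and diodes, and collects two spanning tree estimates. Section \ref{sec3} studies local modifications of a network. Proposition \ref{key} is proved in Section \ref{sec4}, and Theorem \ref{main} in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

\subsection{Notation and constants}

For $U\subset\Z^2$, write $\partial U$ for its outer vertex boundary. If $U$ is a square, $kU$ is the concentric square with $k$ times the side length. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on a small parameter $w$, which is eventually chosen in terms of $\varepsilon$. Constants that do not depend on $w$ are called absolute. We use the Harnack inequality, the difference and mean value estimates for discrete harmonic functions, and the asymptotics of the potential kernel $a$, all of which can be found in \cite[Chapters 4 and 6]{LL}.

\subsection{Networks and forests}

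A \emph{network} is a finite set $D\subset\Z^2$ together with a probability measure $p(v,\cdot)$ for each $v\in D$, called the \emph{row} of $v$, such that the resulting chain leaves $D$ almost surely from every vertex. Vertices outside $D$ are absorbing. A row is \emph{free} if it is that of simple random walk. We put $Z=\det(I-p)$ and $g=(I-p)^{-1}$.

A \emph{forest} is a choice of one arrow $v\to T(v)$ for each $v\in D$, without cycles. By the matrix-tree theorem, $Z^{-1}\prod_vp(v,T(v))$ is a probability measure on forests. It can be sampled by Wilson's algorithm \cite{Wil}, so the forest path from $v$ has the same exit distribution as the chain. Conditioning on some arrows gives the forest of the network in which those rows are deterministic.

Given $x\in D$ and a function $Y$ that is harmonic for the network, let
\[Q(U)=\sum_{v\in U}g(x,v)\sum_{v'}p(v,v')\left(Y(v')-Y(v)\right)^2\]
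be the expected quadratic variation of $Y$ accumulated in $U$. If $|Y|\le1$, then $Q(D)\le1$. If in addition the values of $Y$ on $U$ and its out-neighbours lie in an interval of length $t$, then
\begin{equation}\label{tanaka}Q(U)\le 4t.\end{equation}
To see this, apply optional stopping to a convex function of $Y$ that is quadratic on the interval and affine outside it. Finally, suppose that $x\notin U$ and that only free rows cross between $U$ and its complement. Summation by parts gives
\begin{equation}\label{green}
Q(U)=\frac14\sum_{v\in U,\ v'\notin U,\ v\sim v'}\left(g(x,v)Y(v')^2-g(x,v')Y(v)^2\right).
\end{equation}

\subsection{Spanning tree estimates}

A \emph{double crossing} of an annulus is a pair of vertex-disjoint tree paths that both cross it. By \cite{ABNW}, there is an absolute $c>0$ such that, for the uniform spanning tree of $\Z^2$ and all $t,\lambda\ge1$,
\begin{equation}\label{double}
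\Pb\left(\{t\le|v|\le\lambda t\}\text{ has a double crossing}\right)\le c^{-1}\lambda^{-c}.
\end{equation}
We also need a mixing estimate. Let $A(r,k)=\{v:e^{-k}r\le|v|\le e^kr\}$.

\begin{lem}\label{mix}
Let $1\le k\le k'/4$ and $e^{-k'}r\ge10$. Consider the uniform spanning tree of the graph $A(r,k')$ with some of its boundary vertices identified. Its restriction to $A(r,k)$ is within $O(k/k')$ in total variation of the restriction of the uniform spanning tree of $\Z^2$.
\end{lem}

\begin{proof}
Both laws lie stochastically between the wired and free trees of $A(r,k')$ \cite[Chapters 4 and 10]{LP}. It is therefore enough to sum, over edges $e$ of $A(r,k)$, the difference between the free and wired probabilities of $e$. By Kirchhoff's formula, this difference is the supremum of $|\nabla h(e)|^2$ over functions $h$ of unit energy that are harmonic in the interior of $A(r,k')$.

Let $e=\{y,y'\}$ and $v=a(\cdot-y)-a(\cdot-y')$. Green's identity expresses $\nabla h(e)$ through averages of the flux of $h\nabla v-v\nabla h$ over the innermost and outermost dyadic shells. In each shell we may subtract a constant from $h$, since $v$ has no flux there. The Poincar\'e inequality then gives
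\[|\nabla h(e)|\lesssim \frac{e^{-k'}}{r}+\frac{e^{-k'}r}{|y|^2}+|v(o)|\,|\mathrm{flux}(h)|\lesssim\frac1{|y|\sqrt{k'}},\]
where we used that a flux $\phi$ requires energy of order at least $\phi^2k'$. Squaring and summing over $e$ proves the lemma.
\end{proof}

\subsection{Diodes}

The \emph{threshold} of a vertex of height $h$ is $4-h$. In a burning process, a vertex may burn once the number of its burnt neighbours reaches its threshold. A stable configuration is recurrent exactly when all of $\Lambda_N$ burns from the outside \cite{Dhar}.

Let $i=(-2,0)$, $j=(2,0)$ and $\dd=\Lambda_2\setminus\{i,j\}$. We call $\partial\dd$ the \emph{ring}. The \emph{diode} is the following pattern of thresholds on $\dd$.
\begin{itemize}
\item The \emph{wire} $\{(-1,0),(0,0),(0,1),(1,1)\}$ has threshold $1$.
\item The \emph{gate} $(1,0)$ has threshold $2$.
\item The other vertices, the \emph{insulators}, are put in any fixed order. Each has threshold $4$ minus the number of later insulators adjacent to it.
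\end{itemize}
Every insulator has a neighbour that is not an insulator, so all thresholds are positive.

\begin{lem}\label{diode}
Burn some vertices of the ring, in any order, and let the diode burn according to its thresholds. The gate burns if and only if $i$ has been burnt. No vertex of $\dd$ burns before one of its neighbours in the ring, except that the gate may burn before $j$. If the whole ring is burnt, then all of $\dd$ burns.
\end{lem}

\begin{proof}
Regard all non-insulators as earlier than the insulators. Consider the first insulator to burn before one of its earlier neighbours. Some later neighbour must already have burnt, and that neighbour burnt before one of its own earlier neighbours, a contradiction. Hence insulators never help the wire, the gate or the ring. Until $i$ burns, the gate can have only $j$ as a burnt neighbour, so neither it nor the wire burns. Once $i$ burns, the wire burns, and the gate has two neighbours in the wire. If the ring is burnt, the insulators then burn in order.
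\end{proof}

Thus a diode acts on its surroundings as if $\dd$ were deleted and one directed edge were added, through which $i$ helps $j$. We call this the \emph{diode modification} of the graph.

There is a matching event for forests. Fix a spanning tree of $\dd\cup\{i\}$ oriented towards $i$. A forest \emph{has a diode} at $\dd$ if its arrows in $\dd$ are those of this tree, and no vertex of the ring points into $\dd$ except possibly $j$ to the gate. Such forests correspond bijectively to the forests of the modified graph, in which $j$ may point to $i$. We also use translates of the diode and of its rotation by a right angle.

\section{Local modifications of a network}\label{sec3}

The estimates of this section are deterministic. They describe how a change of rows inside a square is seen from outside.

\subsection{Scatterers}

Let $U\subset U'\subset U''$ be concentric squares with sides of order $\ell$, whose boundaries are at least $w\ell$ apart, and put $\Gamma=\partial U'$. A \emph{scatterer} in $U$ is a choice of rows on $U$, supported in $U\cup\partial U$, under which $U$ is left almost surely. The free scatterer is denoted by $\one$. We insert scatterers into networks that are free on $U''\setminus U$ and enter $U''$ only by nearest-neighbour steps. The \emph{weight} $\wt(\sigma)$ is $Z(\sigma)/Z(\one)$ for the network with $D=U''$.

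A \emph{medium} in $U$ is a formal real linear combination of scatterers. We identify two media if they give the same determinant for every real choice of the rows outside $U$ that involves no vertex of $U$ other than those adjacent to $\partial U$. Media in well-separated squares are combined multilinearly. Define
\[\|\Psi\|=\inf\Big\{\sum_k|c_k|\wt(\sigma_k):\ \Psi=\sum_kc_k\sigma_k\Big\}.\]
An \emph{observable} is a quantity $X$ such that $ZX$ is a linear function of the medium. By Cramer's rule and Jacobi's identity, the following are observables when only vertices outside $U$ are involved: values of harmonic functions with given boundary data, values of $g$, and $2\times2$ minors of $g$ or of the exit kernel. For a positive combination $\Psi$ of scatterers, we write $X(\Psi)=(ZX)(\Psi)/Z(\Psi)$.

Let $m$ be the free exit distribution from the centre of $U''$, and let $P_\sigma(v,\cdot)$ be the exit distribution from $U''$ with $\sigma$ inserted. A chain started near $\Gamma$ returns from $U$ to $\Gamma$ at most a geometric number of times before it exits. So the Harnack inequality in $U''\setminus U$ gives $P_\sigma(v,\cdot)\asymp m$ for $v$ \emph{near} $\Gamma$, meaning within distance $w\ell/2$.

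For a kernel $P$ from $\Gamma$ to $\partial U''$, let $\Phi(P)$ be the medium in $U''$ with rows $P$ on $\Gamma$ and free rows elsewhere, scaled so that $\Phi(P_\one)=\one$. Taking a Schur complement shows that, as media in $U''$,
\begin{equation}\label{reduce}\sigma=\wt(\sigma)\Phi(P_\sigma).\end{equation}
Determinants are affine under perturbations of rank one, and hence so is $\Phi$.

Call a kernel $\varphi\otimes m'$ \emph{elementary} if $|\varphi|\le1$, $|m'|\le m$ and $m'$ has total mass zero. For a kernel $E$ with zero row sums, let $|E|$ be the infimum of $\sum|\lambda_k|$ over representations $E=\sum\lambda_kE_k$ with $E_k$ elementary.

Suppose that $u$ is harmonic and bounded by $1$ near $\Gamma$. Multiplying by a smooth cutoff and expanding in a discrete Fourier series gives
\begin{equation}\label{fourier}
u|_\Gamma=\sum_k\lambda_k(u)\varphi_k,\qquad|\varphi_k|\le1,\qquad\sum_k\sup_u|\lambda_k(u)|\lesssim1,
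\end{equation}
where the $\varphi_k$ are fixed and the $\lambda_k$ are linear. Consequently, if $E(\cdot,y)/m(y)$ is harmonic and bounded by $\alpha$ near $\Gamma$ for each $y$, and $E$ has zero row sums there, then $|E|\lesssim\alpha$. We may therefore fix a convex set of Markov kernels
\[\mathcal A=\{P:\ P(v,\cdot)\ge c_1m\text{ for all }v,\ |P-P_\one|\le C_1\}\]
that contains a ball of fixed radius around each $P_\sigma$ and around $1\otimes m$.

\subsection{Comparison and linearisation}

Fix a surrounding network, boundary data for a harmonic function $Y$, and $x\notin U''$. Let $\sg$ be the expected number of crossings from $\Gamma$ to $\partial U''$ made by the chain from $x$, and let $\so=\inf_cm(|Y-c|)$. In every application, $\sg$ and $\so$ are computed in the whole network.

\begin{lem}\label{compare}
The following hold uniformly in the surrounding network and in the scatterers $\sigma,\sigma'$.
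\begin{enumerate}
\item[(a)] $Z(\sigma)\asymp\wt(\sigma)Z(\one)$, $\sg(\sigma)\asymp\sg(\sigma')$ and $\so(\sigma)\asymp\so(\sigma')$.
\item[(b)] $|Y_\sigma(x)-Y_{\sigma'}(x)|\lesssim\sg\so\lesssim\|Y\|_\infty$ and $\sg\so^2\lesssim Q(U'')$. The oscillation of $Y$ near and inside $\Gamma$ is $O(\so)$, and $g(x,\cdot)\lesssim\sg$ halfway between $\partial U$ and $\Gamma$.
\item[(c)] Up to a factor not depending on the surrounding network, $Z(\one)\asymp qZ^\dagger$. Here $Z^\dagger$ is the determinant when $\Gamma$ is absorbing, and $q$ is the probability that the chain started from $m$ never hits $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{reduce}, we may work with $\Phi(P)$ for $P\in\mathcal A$, in which case $\sg=\sum_{v\in\Gamma}g(x,v)$. Consider $P+t\varphi\otimes m'$ with $\varphi\otimes m'$ elementary. For $|t|\le c_1$ this is a Markov kernel, so $Z$, $Z\sg$ and $Z(\|Y\|_\infty\pm Y(x))$ are affine and nonnegative in $t$. Their logarithmic derivatives at $t=0$ are thus bounded. Moreover,
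\[\frac d{dt}\log Z=-m'(g\varphi),\qquad\frac d{dt}Y=m'(Y)\,g\varphi,\qquad\so=\sup_{m'}m'(Y).\]
So $|m'(g\varphi)|\lesssim1$ for every elementary kernel. It follows that the derivative of $\so$ is $O(\so)$ and that of $Y(x)$ is $O(\sg\so)$. Integrating along a segment in $\mathcal A$ gives (a) and the first bound of (b). The choice $\varphi=1$ gives $\sg\so\lesssim\|Y\|_\infty$.

The other claims in (b) concern the original scatterer. Since $P_\sigma\asymp m$, the increment of $Y$ over a crossing has variance at least $c\so^2$, and the oscillation bound holds. During a crossing, the chain spends expected time $O(\ell^2)$ in $U''\setminus U$, which bounds $g$ by the mean value estimate. For (c), take $P=1\otimes m$ and use the rank-one determinant formula.
\end{proof}

We will use two consequences of (a) repeatedly. First, if an observable satisfies $|X|\le1$ for all scatterers, then $|(ZX)(\Psi)|\lesssim\|\Psi\|Z(\one)$ for every medium $\Psi$. Second, taking $\sigma$ deterministic,
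\begin{equation}\label{laws}
\text{the laws of the arrows in $U$, in any two networks free on $U''$, have bounded ratio.}
\end{equation}

In the next lemma, media in $U''$ are normed using two further squares around $U''$.

\begin{lem}\label{smooth}
The first and second derivatives of $\Phi$ are bounded on $\mathcal A$. If $P,P+E\in\mathcal A$ and $E-E'$ has rank at most one, then
\[\|\Phi(P+E)-\Phi(P)-D\Phi(P)E\|\lesssim|E'|\left(|E|+|E'|\right).\]
\end{lem}

\begin{proof}
Since $\Phi$ is affine in each elementary direction, a first or second derivative in such directions equals a finite difference with step $c_1/4$. The kernels in this difference are Markov, and their images under $\Phi$ have bounded weight by the proof of Lemma \ref{compare}(a). Linearity gives the first claim. The second derivative vanishes on the pair $(E-E',E-E')$, so Taylor's formula gives the second.
\end{proof}

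\section{Spanning forests with observed diodes}\label{sec4}

Fix a small $w$ such that $1/w$ is a power of two, and put $M=1/w+1$. Let $\ell_0$ be a large power of two. Throughout this section, $o(1)$ refers to $\ell_0\to\infty$ and is uniform in everything except $w$.

A \emph{cell} is a translate of a fixed rectangle that contains a horizontal and a vertical copy of $\dd\cup\partial\dd$, well separated. For a square $B$ of side $\ell$ and $1\le k\le5$, obtain $U_k(B)$ by removing a margin of width $(6-k)w\ell$ from $B$. A \emph{block of level} $0$ is a square of side $\ell_0$ with a cell at its centre. A \emph{block of level} $n+1$ is a square $B$ of side $\ell_{n+1}=K_n\ell_n$ in which $U_1(B)$ is tiled by blocks of level $n$. Here the $K_n$ are any powers of two with
\begin{equation}\label{scales}
\delta_n^{-1/100}\le K_n\le\delta_n^{-1/50},\qquad\delta_0=\ell_0^{-2.9},\qquad\delta_{n+1}=\delta_n^{1+\gamma},
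\end{equation}
where $\gamma\in(0,1/10)$ is an absolute constant chosen in Lemma \ref{markov}. For $n\ge2$, the ranges of possible values of $\ell_n$ and $\ell_{n+1}$ overlap. Hence every power of two $\ell\ge\ell_0^2$ is the side of a block of level at most $C\log\log\ell$, with $C$ absolute.

Given a forest, let $\omega$ be its arrows in the cells of a block $B$, and let $s=(s_y)$ be the indicators of the diodes in these cells. The \emph{observation} $z=(z_y)$ is obtained by flipping each $s_y$ independently with probability $1/4$.

Consider a network that is free on $MB$, a vertex $x\notin MB$, and a harmonic function $Y$. Let $Y_z(v)$ be the conditional expectation, given $z$, of the value of $Y$ at the end of the forest path from $v$. In $MB$, this function is harmonic outside the cells. Let
\[\phi_B=-\sum_{v\in B}\Delta Y_z(v)\]
be its flux, where $\Delta$ is the generator of simple random walk. Finally, put $Q^*(B)=M^{-2}Q(MB)$.

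\begin{prop}\label{key}
There are absolute constants $c_0,C_0>0$ such that the following holds with $\eta=C_0w$ and $\kappa_n=c_0(1-\eta)^n\ell_0^{-2}$. If $w$ is small, $\ell_0$ is large, and $B$ is a block of level $n$ with $\kappa_n\ge\ell_0^{-9/4}$, then in the above setting
\[\Cov\left(\phi_B,Y_z(x)\right)\ge\kappa_n\left(Q(B)-\eta Q^*(B)\right).\]
\end{prop}

The proof has three parts. We first condition on all of $\omega$, which gives a network, and show that its chain is close to Brownian motion. We then show that conditioning on $z$ alone approximately gives a network as well. Proposition \ref{key} follows by induction on $n$.

\subsection{Conditioning on all arrows in the cells}

In this subsection, the cells are any collection whose centres are at least $\ell_0$ apart. Let $S$ be a square of side $t\ge\ell_0$. Let $S^+$ be a concentric square whose margin around $S$ lies between $ct$ and $t$. Sample $\omega$, on the cells contained in $S$, from the forest of the free network on $S^+$. Write $u_f$ and $u_f^0$ for the harmonic extensions of boundary data $f$ in the conditioned network and in the free network. For $S^+=2S$, put
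\[e(S)=\sup_{|f|\le1}\|u_f-u_f^0\|_\infty.\]

Call an annulus $\{t<|v-v_0|_\infty<4t\}$ \emph{good} if the following holds from every vertex of its middle ring $\{|v-v_0|_\infty=2t\}$. With probability at least $c_2$, the conditioned chain makes a circuit around $v_0$ on each side of the middle ring before it leaves the annulus. Here $c_2$ is a small absolute constant.

\begin{lem}\label{hidden}
\begin{enumerate}
\item[(a)] Let $S^+=U_3(B)$ for a block $B$, and let $P_\omega$ be the exit kernel from $\partial U_2(B)$ given the arrows in the cells of $B$. Then $\E|P_\omega-P_\one|^4\lesssim\ell_0^{-4}$.
\item[(b)] $\E e(S)=o(1)$.
\item[(c)] Let $t\ge100\ell_0$, and consider a network that is free on $\{t/2<|v-v_0|_\infty<8t\}$. Given all arrows outside this set, the above annulus is good with probability $1-o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Pointwise moments.} We use a covariance identity of the type familiar from Stein's method \cite{Cha}. Let $|f|\le1$ and $u=u_f$. For a cell $y$, let $u^y$ be the solution with this cell left free. It is the conditional expectation of $u$ given the other cells. Hence the restriction $\xi_y$ of $-\Delta u$ to the cell has conditional mean zero. With $G$ the free Green function, and $g^y$ the Green function with $y$ left free,
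\[u-u^0_f=\sum_yG\xi_y,\qquad u-u^y=g^y\xi_y.\]
Let $v$ be at distance at least $\ell_0/3$ from the centres of the cells. Define $\sg_y$ and $\so_y$, for the starting point $v$, using squares of side comparable to $\ell_0/4$ around $y$. Apply Lemma \ref{compare} to these squares, and also to squares of bounded size. With the difference estimate for $u^y$, this gives
\[|\xi_y|\lesssim\so_y/\ell_0,\qquad|u(v)-u^y(v)|\lesssim\sg_y\so_y/\ell_0\lesssim1/\ell_0.\]
Put $X=u(v)-u_f^0(v)$ and $X_y=u^y(v)-u_f^0(v)$. For $k=1,2$,
\[\E X^{2k}=\sum_y\E\left[(G\xi_y)(v)\left(X^{2k-1}-X_y^{2k-1}\right)\right]\lesssim\ell_0^{-2}\,\E\Big[(X^2+\ell_0^{-2})^{k-1}\sum_yG(v,y)\sg_y\so_y^2\Big].\]
The terms $\sg_y\so_y^2$ are bounded by the quadratic variations in disjoint squares. If $v$ is at distance of order $t$ from $S$, then $G(v,y)\lesssim1$, and we get $\E X^4\lesssim\ell_0^{-4}$. For general $v$ away from $\partial S^+$, the last sum is at most a constant times $\sum_{k\ge0}Q(v+\Lambda_{2^{2-k}t})$. The mean oscillation of $u$ on the $k$th of these squares is $O(2^{-ck})$ by \eqref{double} and \eqref{laws}. So \eqref{tanaka} gives $\E X^2\lesssim\ell_0^{-2}$.

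\emph{The supremum over $f$.} Choose intermediate squares $S\subset S'\subset S''\subset S^+$. Let $\chi(v)$ be the mean of $u_f^0$ when the conditioned chain from $v$ exits $S''$, minus $u_f^0(v)$. The chain makes at most a geometric number of crossings from $\partial S'$ to $\partial S''$. Therefore
\[|u_f(v)-u_f^0(v)|\lesssim|\chi(v)|\mathbf 1_{\{v\in S'\}}+\max_{\partial S'}|\chi|.\]
Expand $u_f^0$ on $\partial S''$ as in \eqref{fourier}. Apply the pointwise bounds in $S''$ to each $\varphi_k$, using \eqref{laws}, and use the mean value estimate near $\partial S'$. Both moment bounds then hold with a supremum inside the expectation, taken over all $f$ with $|u_f^0|\lesssim1$ near $\partial S''$. The fourth moment bound also holds with a supremum over $v\notin S'$. This proves (a) for blocks of positive level. At level $0$, the bound on $\xi_y$ gives it directly.

\emph{Brownian approximation.} Consider chains whose jumps are negligible on the scale of a square. Suppose that the rescaled polynomials $x_1,x_2,x_1x_2,x_1^2-x_2^2$ are approximated uniformly on the square by harmonic functions $u_1,\dots,u_4$. Then $u_1u_2-u_3$ and $u_1^2-u_2^2-u_4$ are uniformly small semimartingales whose compensators have bounded expected variation. Their martingale parts are therefore small in $L^2$, and hence so are the compensators $\langle u_1,u_2\rangle$ and $\langle u_1\rangle-\langle u_2\rangle$. By the martingale invariance principle, the chains converge to Brownian motion up to time change, uniformly in the starting point.

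It follows that there is an absolute $e_0>0$ such that an annulus of radius $t$ is good whenever $e(S)\le e_0$ for all squares $S$ in a fixed finite family, of side $t/100$, whose central halves cover it.

A good annulus gives a Harnack inequality on its middle ring, by the usual planar argument (cf.\ \cite{YY}). Indeed, from a point of that ring where a nonnegative harmonic function is largest, there is a path to the boundary of the annulus along which the function is at least as large. One of the two circuits meets this path. In particular, the oscillation of a harmonic function contracts inwards by a fixed factor across a good annulus.

\emph{Induction on the scale.} If $t\le\ell_0^{6/5}$, then $S$ contains $O(\ell_0^{2/5})$ cells, and $e(S)\lesssim\ell_0^{-3/5}\log\ell_0$ deterministically. Now let $t$ be larger, and suppose that $\Pb(e>e_0)\le p_0$ at all smaller scales, for every collection of cells. Here $p_0$ is a small absolute constant.

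Fix $J$, and take a net of mesh comparable to $100^{-J}t$ in a neighbourhood of $S$, keeping distance $\ell_0/3$ from the centres of the cells. Around each net point take the annuli of radii $100^{-k}t$, $1\le k<J$. By \eqref{laws}, each is bad with conditional probability at most $Cp_0$ given the others. If $p_0$ is small, then with probability $1-O(2^{-J})$ at least half of them are good around every net point. On this event, $e(S)$ is at most $O(e^{-cJ})$ plus the largest error on the net, and the latter is $o(1)$ in probability. Choosing first $J$ and then $\ell_0$ closes the induction. The same bound with arbitrary $J$ gives (b). Finally, (b) and \eqref{laws} give (c).
\end{proof}

\subsection{Approximation by a network}

We now regard $z$ as a parameter, and write $\Ez$ for the uniform average over $z$. For a block $B$ with $k$ diode positions and $k'$ cell vertices, define a medium in $U_3(B)$ by
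\[\Psi_B(z)=\sum_\omega2^k\,\Pb(z\mid\omega)\,4^{-k'}\sigma_\omega.\]
The sum is over acyclic $\omega$, and $\sigma_\omega$ has the deterministic rows $\omega$ in the cells and is free elsewhere. Determinants are multilinear in the rows, so $\Ez\Psi_B=\one$. In any surrounding network, $Z(\Psi_B(z))/Z(\one)$ is the density of the observation, and $X(\Psi_B(z))=\E[X(\sigma_\omega)\mid z]$ for every observable $X$. Under $\Ez$, the media of disjoint blocks are independent.

Weights, norms, $\sg$ and $\so$ for a block refer to the triple $U_3\subset U_4\subset U_5$, while $\Phi$ refers to $U_1\subset U_2\subset U_3$. Put $d_B=\|\Psi_B/\wt(\Psi_B)-\one\|$. Lemmas \ref{smooth} and \ref{hidden}(a), together with \eqref{laws} and Jensen's inequality, give
\begin{equation}\label{size}\Ez\left[\wt(\Psi_B)\,d_B^4\right]\lesssim\ell_0^{-4}.\end{equation}

\begin{lem}\label{markov}
If $\gamma$ is a small absolute constant and $\ell_0$ is large, then for every block $B$ of level $n$ there is a positive multiple $\widehat\Psi_B(z)$ of a scatterer in $U_3(B)$ such that
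\[\wt(\widehat\Psi_B)=\wt(\Psi_B),\qquad\Ez\|\Psi_B-\widehat\Psi_B\|\le\delta_n.\]
\end{lem}

\begin{proof}
It is enough to approximate $\Psi_B$ by a real multiple of some $\Phi(P)$, since adjusting the weight at most doubles the error.

\emph{Level $0$.} Put the cell at the origin. As in the previous proof, $P_\omega(v,y)-P_\one(v,y)$ has the form $\sum_{v'}G(v,v')\xi(v',y)$, with $v'$ in the cell and $|\xi(v',y)|\lesssim m(y)/\ell_0$. Also $G(v,v')=G(v,o)+O(1/\ell_0)$. So the perturbation has norm $O(\ell_0^{-1})$, and it is within $O(\ell_0^{-2})$ of a rank-one kernel with left factor $G(\cdot,o)$. The same holds for averages of these perturbations. By Lemma \ref{smooth}, replacing the mixture by its mean kernel costs $O(\ell_0^{-3})$.

\emph{Expansion.} Let $B$ have level $n+1$. Write $K=K_n$ and $\delta=\delta_n$, and let $b$ range over the sub-blocks of $B$. Put $t_b=\|\Psi_b-\widehat\Psi_b\|/\wt(\Psi_b)$, so that $t_b\le2$. Let $\Xi$ be the product of the $\widehat\Psi_b$, and let $\Xi_b$ be the same product with $\Psi_b$ in position $b$.

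In any surrounding network, $\Ez Z(\widehat\Psi_b)=(1+O(\delta))Z(\one)$. Expand $\Psi_B$ in the errors $\Psi_b-\widehat\Psi_b$, and average over one block at a time using Lemma \ref{compare}(a). A term with $k$ errors has mean norm at most $(C\delta)^k(1+C\delta)^{K^2}$. Hence
\begin{equation}\label{expand}
\Ez\|\Psi_B-\Xi\|\lesssim\delta K^2,\qquad\Ez\Big\|\Psi_B-\Xi-\sum_b(\Xi_b-\Xi)\Big\|\lesssim\delta^2K^4.
\end{equation}
For the same reason, in any network, replacing some of the $\Psi_b$ by $\widehat\Psi_b$ changes $ZX$ by $O(\delta K^2)Z(\one)$ in mean, uniformly over observables with $|X|\le1$.

\emph{The effect of one block.} Write $\Xi=A\,\Phi(P)$ with $A>0$, and work in the network $U_3(B)$ with the $\widehat\Psi_b$ inserted. Fix $v_0\in\partial U_2(B)$. Let $\sg_b$ refer to the starting point $v_0$. Let $\so_b$ be the largest value of $\so$ at $b$ among the harmonic functions $P(\cdot,y)/m(y)$. We claim that
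\begin{equation}\label{qv}\sum_b\sg_b\so_b^2\lesssim1.\end{equation}
By \eqref{fourier}, it is enough to prove this for the harmonic extension into $U_2(B)$ of a single $\varphi_k$. That follows from Lemma \ref{compare}(b), because the chain crosses from $U_1(B)$ to $\partial U_2(B)$ a bounded number of times on average.

Let $H_b$ be the hitting kernel of $\partial U_4(b)$, which does not depend on the scatterer in $b$. With suprema over $|f|\le1$ and over $v$ near $\partial U_2(B)$, put
\[\mu_b=\sup\left|H_bf(v)H_b1(v_0)-H_bf(v_0)H_b1(v)\right|.\]
The values $H_b1(v)$ are comparable to $H_b1(v_0)$ by the Harnack inequality. Therefore
\[\Big|H_bf(v)-H_b1(v)\frac{H_bf(v_0)}{H_b1(v_0)}\Big|\lesssim\min\Big\{H_b1(v_0),\frac{\mu_b}{H_b1(v_0)}\Big\}\osc f\le\sqrt{\mu_b}\,\osc f.\]
Now change the scatterer in $b$ arbitrarily, and let $E$ be the resulting change in $P$. Then $E(\cdot,y)/m(y)=H_bf_y$ for some $f_y$, and $\osc f_y\lesssim\so_b$ by Lemma \ref{compare}(b). So $E$ is the sum of a rank-one kernel with left factor $H_b1$ and a kernel $E'$, where
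\[|E|+|E'|\lesssim\min\{1,\sg_b\so_b\},\qquad|E'|\lesssim\sqrt{\mu_b}\,\so_b.\]
The error in Lemma \ref{smooth} is thus $O(\beta_b)$, where $\beta_b=\min\{1,\sqrt{\mu_b}\,\sg_b\so_b^2\}$.

\emph{A bound on $\mu_b$.} Make $\partial U_4(b)$ absorbing, and first condition on all of $\omega$. There are at least $c\log K$ well-separated annuli around $b$ with radii between $100\ell_n$ and $w\ell_{n+1}/100$. By Lemma \ref{hidden}(c), half of them are good, except with probability at most $K^{-10}$.

Let $\lambda_-$ and $\lambda_+$ be the extreme values of $H_bf/H_b1$ outside a given ring. In the next good annulus, apply the Harnack inequality to $H_bf-\lambda_-H_b1$ and $\lambda_+H_b1-H_bf$. Together with the maximum principle, this shows that $\lambda_+-\lambda_-$ contracts outwards by a fixed factor. So for the network conditioned on $\omega$, the quantity $\mu_b$ is at most $K^{-c_3}$ except with probability $K^{-10}$. Here $c_3\in(0,1)$ is absolute.

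The minors defining $\mu_b$ are bounded observables. We may therefore average them over $\omega$ given $z$, and then replace each remaining $\Psi_{b'}$ by $\widehat\Psi_{b'}$. By Markov's inequality, the event $\mu_b>2K^{-c_3}$ has mass $O(K^{-9}+\delta K^3)$ under the weight $Z^\dagger/Z^\dagger(\one)$. By Lemma \ref{compare}(c), removing the absorption costs a factor $O(\log K)$, since $q\le1$ always and $q\gtrsim1/\log K$ in the free network. With \eqref{qv}, this gives
\[\sum_b\Ez[A\beta_b]\lesssim K^{-c_3/2}+K^2\log K\left(K^{-9}+\delta K^3\right)\lesssim K^{-c_3/2}.\]
Up to bounded factors, neither $\beta_b$ nor $A/\wt(\Psi_b)$ depends on the observations in $b$. Consequently,
\begin{equation}\label{gain}\sum_b\Ez[At_b\beta_b]\lesssim\delta K^{-c_3/2}.\end{equation}

\emph{Recombination.} By \eqref{reduce} and Lemma \ref{compare}(a), we have $\Xi_b/A=\Phi(P)+\sum_kc_k\Phi(P+E_k)$ with $\sum|c_k|\lesssim t_b$, where each $E_k$ comes from a change in $b$. Put $u_b=\sum c_k$ and $\bar E_b=\sum c_kE_k/(1+u_b)$. The medium $\Psi_b$ is also a positive combination of scatterers, and has the same weight as $\widehat\Psi_b$. So $1+u_b\asymp1$, and $P+\bar E_b$ is an average of kernels $P_\sigma$. Lemma \ref{smooth}, applied to each $E_k$ and to $\bar E_b$, gives
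\[\|\Xi_b/A-(1+u_b)\Phi(P+\bar E_b)\|\lesssim t_b\beta_b,\qquad|u_b|+|\bar E_b|\lesssim t_b.\]

Let $\tau=\sum_{b\ne b'}t_bt_{b'}$. Averaging over one block at a time gives $\Ez[A\tau]\lesssim\delta^2K^4$. The sum of all the $t_b$ except the largest is at most $\sqrt\tau$. If $\tau$ is below a small constant, it follows that $P+\sum\lambda_b\bar E_b\in\mathcal A$ for all $\lambda_b\in[0,1]$. The bound on the second derivative of $\Phi$ then yields
\[\Big\|\Xi+\sum_b(\Xi_b-\Xi)-A\Big(1+\sum_bu_b\Big)\Phi\Big(P+\sum_b\bar E_b\Big)\Big\|\lesssim A\Big(\tau+\sum_bt_b\beta_b\Big).\]
If $\tau$ is not small, then $\Xi+\sum(\Xi_b-\Xi)$ itself has norm $O(A\tau)$, and we approximate it by zero. By \eqref{expand} and \eqref{gain}, the total error has mean $O(\delta K^{-c_3/2}+\delta^2K^4)$. This is at most $\delta_{n+1}/2$ if $\gamma=c_3/400$ and $\ell_0$ is large.
\end{proof}

\subsection{The covariance bound}

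\begin{proof}[Proof of Proposition \ref{key}]
\emph{Level $0$.} Put the cell at the origin, and normalise $Y$ so that $\sup_{(M/2)B}|\nabla Y|=1$. (If $Y$ is constant there, both the covariance and $Q(B)$ vanish.) Write $g_0=g(x,o)$. The Harnack, mean value and difference estimates give, with absolute constants,
\[g_0\ell_0^2\le CQ^*(B),\qquad Q(B)\le Cg_0\ell_0^2\left(|\nabla Y(o)|^2+M^{-2}\right).\]
By Lemma \ref{compare}, applied to squares of bounded size, $\Delta Y_z$ is bounded on the cell. Since $Y_z(x)-Y(x)$ is the sum of $-g(x,v)\Delta Y_z(v)$ over the cell,
\[\Cov(\phi_B,Y_z(x))=g_0\left(\Var\phi_B+O(1/\ell_0)\right).\]
So it suffices to prove that $\Var\phi_B\ge c|\nabla Y(o)|^2-o(1)$ with $c$ absolute.

Let $Y'$ be the solution conditioned on the horizontal diode. This diode has probability bounded below, by \eqref{laws}. The covariance of $\phi_B$ with its observation is half this probability times the flux of $Y'$, and that flux equals $(Y'(i)-Y'(j))/4$. We claim that the flux is bounded away from zero when the horizontal gradient of $Y$ at $o$ is comparable to $|\nabla Y(o)|$ and bounded away from zero.

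For $v$ in the cell, the function $g(v,v)-g(\cdot,v)-a(\cdot-v)$ is harmonic in $B$, vanishes at $v$, and is at least $-C\log\ell_0$. So it tends to zero locally as $\ell_0\to\infty$. After subtracting constants and passing to a subsequence, $Y$ therefore converges to a linear function $\zeta\cdot v$. Likewise, $Y'$ converges to $\zeta\cdot v$ plus a combination of potential kernels centred in the cell, with coefficients $O(|\zeta|)$.

Suppose that the limiting flux is zero. Then the correction is bounded and the limit takes equal values at $i$ and $j$, so the limit is harmonic for simple random walk on $\Z^2\setminus\dd$. This graph is symmetric under the reflection exchanging $i$ and $j$. By the maximum principle, the odd part of the limit has the strict sign of $\zeta_1$ at $j$ unless $\zeta_1=0$. Hence $\zeta_1=0$. The same argument for the vertical diode gives $\zeta_2=0$ when its flux vanishes. By compactness, the two limiting fluxes have total size at least $c|\zeta|$, as required.

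\emph{Splitting the covariance.} Let $B$ have level $n+1$, and keep the notation $K,\delta,b,\Xi$ of the previous proof. Define $\sg_B$ and $\so_B$ using the triple $B\subset2B\subset3B$. Then $\sg_B\so_B^2\le CQ^*(B)$ with $C$ absolute.

We have $\phi_B=\sum_b\phi_b$. Each $\phi_b$ is an observable, since it can be computed as a flux across $\partial U_4(b)$. For all choices of scatterers in the sub-blocks, $|\phi_b|\lesssim\so_B$, and the value at $x$ differs from $Y(x)$ by $O(\sg_B\so_B)$. The map $(Z,X_1,X_2)\mapsto X_1X_2/Z$ is Lipschitz on the cone $|X_1|,|X_2|\le Z$. So in
\[\Cov(\phi_b,Y_z(x))=\Ez\left[Z\phi_b\,(Y_z(x)-Y(x))\right]/Z(\one),\]
we may replace $\Psi_{b'}$ by $\widehat\Psi_{b'}$ for every $b'$ outside $b^+=(M+2)b$, at a cost $O(\delta K^2)Q^*(B)$.

Fix the observations outside $b^+$. Let $\mathcal N_b$ be the resulting network with $b^+$ left free, and let $Y_b$ and $Q_b$ refer to it. Put $\mathcal K_b=\sg\so^2$ for the three squares obtained by removing margins $3w\ell_n$, $2w\ell_n$ and $w\ell_n$ from $b^+$. The average of $Z\phi_b$ over the observations in $b$ is zero, so we may centre at $Y_b(x)$ instead of $Y(x)$.

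For $b'\subset b^+$, write $\Psi_{b'}=a_{b'}(\one+\rho_{b'})$ with $a_{b'}=\wt(\Psi_{b'})$. Then $\Ez a_{b'}=1$ and $\Ez[a_{b'}\rho_{b'}]=0$. Put $d=\sum_{b'}\|\rho_{b'}\|$. Expand multilinearly, using Lemma \ref{compare}. For certain linear functionals $L$ and $L_{b'}$,
\[Z=Z(\mathcal N_b)(1+O(d))\prod a_{b'},\quad\phi_b=L(\rho_b)+O(d^2\so),\quad Y_z(x)-Y_b(x)=\sum L_{b'}(\rho_{b'})+O(d^2\sg\so).\]
Only $\rho_b$ appears in the linear part of $\phi_b$, because a free block has no flux. The cross terms have mean zero. The diagonal term is the same as when $b$ alone is observed in $\mathcal N_b$. By \eqref{size} and the induction hypothesis, the contribution of $b$ is therefore at least $Z(\mathcal N_b)/Z(\one)$ times
\begin{equation}\label{oneblock}
\kappa_n\left(Q_b(b)-\eta M^{-2}Q_b(Mb)\right)-O(\ell_0^{-3})\mathcal K_b.
\end{equation}

\emph{Summing the quadratic variations.} Let $\widehat Q$ refer to the network with all the $\widehat\Psi_b$ inserted, and put $\widehat\Ez[\,\cdot\,]=\Ez[Z(\Xi)\,\cdot\,]/Z(\one)$. Consider the vertices within $w\ell_n$ of $\partial b$ or $\partial(Mb)$. There, both $g(x,\cdot)$ and the solution are harmonic for simple random walk, for every choice of scatterers in the blocks of $b^+$. Moreover, $g\lesssim\sg$ by the Harnack inequality along the free margins, and the solution has oscillation $O(\so)$.

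These quantities are observables. Inserting the $\widehat\Psi_{b'}$ into $\mathcal N_b$ thus changes them by $O(\hat d\sg)$ and, modulo constants, $O(\hat d\so)$, where $\hat d=d+\sum t_{b'}$. By \eqref{green} and the difference estimates, $Q_b(b)$ and $Q_b(Mb)$ change by $O(\hat d\mathcal K_b)$. The weighted mean of $\hat d$ is $O(\ell_0^{-1})$, and $\mathcal K_b\lesssim\widehat Q(b^+)$. Summing \eqref{oneblock} over $b$, we obtain
\begin{equation}\label{summed}
\Cov(\phi_B,Y_z(x))\ge\kappa_n\widehat\Ez\left[\widehat Q(U_1(B))-\eta\widehat Q(B)\right]-O(\ell_0^{-3})\widehat\Ez\widehat Q(B)-O(\delta K^4)Q^*(B).
\end{equation}
The same argument at $\partial B$, using \eqref{size} and \eqref{expand}, gives $\widehat\Ez\widehat Q(B)=Q(B)+o(1)Q^*(B)$.

\emph{The margin.} It remains to show that, with $C_2$ absolute,
\begin{equation}\label{margin}\widehat\Ez\widehat Q(B\setminus U_1(B))\le(C_2w+o(1))Q^*(B).\end{equation}
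Values of harmonic functions are observables. So Lemma \ref{hidden}(b) and Jensen's inequality show that the analogue of $e(B)$ for $\Xi$ has $\widehat\Ez$-mean $o(1)$. (Inside the sub-blocks, use the maximum principle.) Hence, outside an event of mass $o(1)$, the chain in $2B$ is arbitrarily close to Brownian motion, uniformly in its starting point. On the same event, the solution has oscillation at most $Cw\so_B$ on every ball of radius $2w\ell_{n+1}$ that meets $B$.

Cut the path into pieces of displacement $w\ell_{n+1}$. As for Brownian motion, the expected number of pieces that meet the margin during one visit to $2B$ is at most $C/w$. Each such piece contributes at most $Cw^2\so_B^2$, and the expected number of visits is at most $C\sg_B$. On the exceptional event, use $\widehat Q(B)\le C\sg_B\so_B^2$. This proves \eqref{margin}.

By \eqref{scales}, the error terms in \eqref{summed} are $o(\ell_0^{-9/4})Q^*(B)$. Hence
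\[\Cov(\phi_B,Y_z(x))\ge\kappa_n\left((1-\eta)Q(B)-(C_2w+o(1))Q^*(B)\right).\]
This closes the induction, provided that $C_0\ge4C_2$ and $\eta\le1/2$.
\end{proof}

\section{Avalanche estimates}\label{sec5}

We now return to the sandpile. We first establish the symmetry of diodes under a wave, then use Proposition \ref{key} to build a test for the orientation of the forest, and finally combine the two.

\subsection{Waves and diodes}

We recall the wave decomposition of \cite{IKP} (see also \cite{BHJ}). Let $\mathcal R_N^\circ$ be the set of stable configurations on $\Lambda_N\setminus\{o\}$ that burn completely from $o$ and the outside together. For $\zeta\in\mathcal R_N^\circ$, let the \emph{wave} $W(\zeta)\ni o$ be the set burnt from $o$ alone. Let $\mathsf T\zeta$ be the result of toppling each vertex of $W(\zeta)$ once.

We encode $\zeta$ by $W$ and by positive \emph{side thresholds} $\theta$. These are required to burn $W$ from $o$ using only edges inside $W$, and to burn $W^c$ from the outside using only edges inside $W^c$. Let $n(v)$ be the number of neighbours of $v$ on the other side. Then
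\[\text{$\zeta$ has thresholds }\theta+n\mathbf 1_{W^c},\qquad\text{$\mathsf T\zeta$ has thresholds }\theta+n\mathbf 1_W.\]
Either configuration determines $(W,\theta)$, since $W^c$ is the set burnt in $\mathsf T\zeta$ from the outside alone. So $\mathsf T$ is a permutation of $\mathcal R_N^\circ$.

Suppose that a recurrent configuration has height $3$ at $o$, and let $\zeta_0$ be its restriction to $\Lambda_N\setminus\{o\}$. Its avalanche consists of the waves of $\zeta_k=\mathsf T^k\zeta_0$, up to the first wave that misses a neighbour of $o$. Burning from the outside reaches a neighbour of $o$ in $\zeta_0$, but in no later $\zeta_k$ of the avalanche. Hence each element of $\mathcal R_N^\circ$ occurs at most once among all avalanches.

Fix diode positions that are well separated from each other, from $o$ and from the boundary. Let $s(\zeta)$ be the vector of diode indicators. Say that a position is \emph{cut} if its ring meets both $W$ and $W^c$. For a function $F$ of $s$, let $\partial_yF$ be its increment in the coordinate $y$.

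\begin{lem}\label{swap}
\begin{enumerate}
\item[(a)] Prescribe $s$ and the part of $W$ outside the copies of $\dd$. The number of $\zeta\in\mathcal R_N^\circ$ with these data equals the number of forests with roots $o$ and the outside that have the same data, $W$ being the component of $o$. Similarly, the law of $s$ under $\nu_N$ is its law under the wired spanning tree.
\item[(b)] Sum over any set of $\zeta$ determined by the part of $W$ outside the copies of $\dd$. Then
\[\sum_\zeta\left(F(s(\mathsf T\zeta))-F(s(\zeta))\right)^2\le\sum_\zeta\sum_{y\text{ cut}}\left(\partial_yF(s(\zeta))\right)^2.\]
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\zeta$ has a diode at $\dd$. Then $W\cap\partial\dd$ determines $W$ and $\theta$ on $\dd$. By Lemma \ref{diode}, the remaining condition on $\theta$ is that each side burns in the diode modification of the graph. The directed edge is used only if $i$ and $j$ lie on the same side.

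The number of threshold functions that burn a rooted directed graph equals its number of rooted spanning trees \cite[Theorem 2.1]{PS}. So the counts in (a) agree when diodes are required on any given subset of the positions. Inclusion--exclusion gives (a).

The condition on $\theta$ outside $\dd$ is symmetric in the two sides. It is therefore also the condition obtained when $\mathsf T\zeta$ has a diode at $\dd$. Thus we can exchange the two fillings of $\dd$, keeping $W$ and $\theta$ fixed elsewhere. This defines an involution that swaps the cases $(s_y(\zeta),s_y(\mathsf T\zeta))=(1,0)$ and $(0,1)$, and we let it act trivially otherwise. These two cases occur only if $y$ is cut, because both sides are connected to their roots.

The involutions at different positions commute. On each orbit, the coordinates of $s(\zeta)$ that vary are independent fair bits, and $s(\mathsf T\zeta)$ is obtained by flipping all of them. The left-hand side of (b), averaged over the orbit, is at most $4\Var F$. The Poincar\'e inequality on the discrete cube completes the proof.
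\end{proof}

\subsection{A test for the orientation}

Fix $\varepsilon\in(0,1)$ and let $\rho$ be large. Let $\ell_0$ be a power of two within a factor $2$ of $(\log\rho)^{\varepsilon/40}$, and put
\[\kappa=\ell_0^{-9/4},\qquad k=\kappa^{-3}.\]
Blocks of side at most $\rho$ have level $O(\log\log\rho)$, with an absolute constant. So we can choose $w$, depending only on $\varepsilon$, such that $\eta$ is small and Proposition \ref{key} applies to all of them.

Let $r\in[\rho^{1/4},\rho^{1/2}]$ be such that $r/(10M)$ is a power of two. Take a block $B$ with this side, centred at $(r,0)$. Let $\mathcal G$ be the event that neither $\{e^{-k}r\le|v|\le r/2\}$ nor $\{2r\le|v|\le e^kr\}$ has a double crossing.

On $\mathcal G$, all tree paths in $A(r,k)$ from a given vertex of $B$ to the outer boundary start with the same edge. If such paths exist for all vertices of $B$, use these edges as arrows, and let $s^{\rm out}$ be the resulting diode indicators. Otherwise, and off $\mathcal G$, set $s^{\rm out}=0$. Define $s^{\rm in}$ in the same way using the inner boundary. Both are functions of the unoriented edges in $A(r,k)$. On $\mathcal G$, if the forest paths from $B$ all end beyond the outer boundary, then $s=s^{\rm out}$. If they all end within the inner boundary, then $s=s^{\rm in}$.

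\begin{lem}\label{test}
There is a function $F$ of the diode indicators in $B$, with values in $[0,1]$, such that $\sum_y(\partial_yF)^2\le C$ everywhere and, for the uniform spanning tree of $\Z^2$,
\[\E F(s^{\rm in})-\E F(s^{\rm out})\gtrsim\kappa^2.\]
\end{lem}

\begin{proof}
Consider the free network on $A(r,k^3)$. Let $W$ be the set of vertices whose forest path ends on the inner boundary, let $Y(v)=\Pb(v\in W)$, and let $x=(-r,0)$. On $MB$ we have $g(x,\cdot)\asymp k^3$ and $|\nabla Y|\asymp k^{-3}r^{-1}$, with absolute constants. So Proposition \ref{key} gives $\Cov(\phi_B,Y_z(x))\gtrsim\kappa k^{-3}$. Since $|\phi_B|\lesssim k^{-3}$ by Lemma \ref{compare}, we get $\Var Y_z(x)\gtrsim\kappa^2$.

Define $F(s)$ to be the mean of $Y_z(x)$ when $z$ is the noisy observation of $s$. Then
\begin{equation}\label{signal}\Cov\left(F(s),\mathbf 1_{\{x\in W\}}\right)=\Var Y_z(x)\gtrsim\kappa^2.\end{equation}
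Given $s$, the $z_y$ are independent, and $\partial_yF(s)$ is a constant multiple of $\Cov(Y_z(x),z_y\mid s)$. Bessel's inequality gives $\sum_y(\partial_yF)^2\le C$.

Next we show that $A(r,k^2)$ rarely meets both $W$ and $W^c$. Choose vertices $x_-$ and $x_+$ on the inner and outer boundaries of $A(r,2k^2)$. By \eqref{double} and Lemma \ref{mix}, with probability $1-O(1/k)$ neither component of $A(r,2k^2)\setminus A(r,k^2)$ has a double crossing. In that case it is impossible that $x_+\in W$ and $x_-\notin W$. Also, $A(r,k^2)$ can meet both sets only if $x_-\in W$ and $x_+\notin W$. So it meets both with probability at most $Y(x_-)-Y(x_+)+O(1/k)=O(1/k)$.

The events $A(r,k^2)\subset W$ and $A(r,k^2)\subset W^c$ are determined by the edges outside $A(r,k^2)$. By Lemma \ref{mix} and \eqref{double}, the conditional means of $F(s)$ on these events are within $O(1/k)$ of $\E F(s^{\rm in})$ and $\E F(s^{\rm out})$, respectively. Since $1/k=\kappa^3$, the result follows from \eqref{signal}.
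\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
The event $\{R\ge r\}$ depends on finitely many heights, so the first inequality follows from weak convergence. For the second, it is enough to prove that, for large $\rho$ and all $N\ge\rho$,
\begin{equation}\label{goal}\nu_N(\rho\le R<\rho^2)\le\exp\left(-(\log\rho)^{1-\varepsilon}\right).\end{equation}
Indeed, we can then sum over $\rho=r,r^2,r^4,\dots$.

Choose admissible radii $r_1,\dots,r_J\in[\rho^{1/4},\rho^{1/2}]$ such that the annuli $A(r_l,k^2)$ are disjoint and $J\asymp k^{-2}\log\rho$. Let $\bar F$ be the average of the corresponding functions from Lemma \ref{test}. Let $e_{\rm out}$ and $e_{\rm in}$ be the averages of their two means, and put $\alpha=(e_{\rm in}-e_{\rm out})/3\gtrsim\kappa^2$. Let $\mu$ give mass $1/|\mathcal R_N|$ to each $\zeta\in\mathcal R_N^\circ$ with $W(\zeta)\subset\Lambda_{\rho^2}$.

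Consider an avalanche with $\rho\le R<\rho^2$. Either $\bar F$ is large at its start, or $\bar F$ is small at a wave that reaches distance $\rho$, or $\bar F$ changes by at least $\alpha$ in between. Since no $\zeta$ occurs twice,
\begin{align}
\nu_N(\rho\le R<\rho^2)&\le\nu_N\left(\bar F\ge e_{\rm out}+\alpha\right)+\mu\left(W\not\subset\Lambda_{\rho-1},\ \bar F\le e_{\rm in}-\alpha\right)\notag\\
&\qquad+\alpha^{-1}\int|\bar F\circ\mathsf T-\bar F|\,d\mu.\label{three}
\end{align}

By Lemma \ref{swap}(a), we may compute with forests. We first remove the dependence of $\mu$ on $N$. If $W\subset\Lambda_{\rho^2}$, then no forest path from the boundary of $\Lambda_{\rho^2+2}$ reaches $o$. Giving $o$ a row that leaves this square turns the arrows in it into a scatterer, without changing the number of their completions. So by Lemma \ref{compare}(a), on events depending on these arrows, $\mu$ is at most a constant times its analogue in the box of radius $\min\{N,4\rho^2\}$. The ratio of the number of two-root forests to the number of trees in that box is a Green function at $o$, which is $O(\log\rho)$. Thus $\mu\lesssim(\log\rho)\Pb^\circ$ on such events, where $\Pb^\circ$ is the uniform law on the two-root forests of that box.

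In the wired tree, $s=s^{\rm out}$ in the $l$th block whenever the corresponding event $\mathcal G$ holds. Under $\Pb^\circ$, suppose that $W$ reaches distance $\rho$ and that $\mathcal G$ holds. Then the block lies in $W$, since otherwise the outer annulus would have a double crossing. So $s=s^{\rm in}$ there.

In both cases, Lemma \ref{mix} applies to each $A(r_l,k)$ conditionally on the edges outside $A(r_l,k^2)$. By \eqref{double}, $\mathcal G$ fails with conditional probability $O(1/k)$, which is much smaller than $\alpha$. The Azuma--Hoeffding inequality now bounds the first two terms of \eqref{three} by
\[C(\log\rho)\exp(-c\alpha^2J)\le C(\log\rho)\exp\left(-c\kappa^{10}\log\rho\right).\]

For the last term, consider one block and its function $F$. Under $\Pb^\circ$, condition on the arrows $\omega$ in its cells. Around each diode position $y$ there are at least $c\log\rho$ well-separated annuli with radii between $100\ell_0$ and $\rho^{1/8}$. By Lemma \ref{hidden}(c) and a union bound, half of them are good for every $y$, except with probability at most $\rho^{-1}$.

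On this event, run Wilson's algorithm from two vertices of the ring at $y$. In each good annulus, the second walk hits the first branch with probability at least $c_2$. Hence $\Pb^\circ(y\text{ is cut}\mid\omega)\lesssim\rho^{-c}$ for all $y$. The increments $\partial_yF(s)$ are determined by $\omega$, and their squares have a bounded sum. So Lemma \ref{swap}(b) gives
\[\int(F\circ\mathsf T-F)^2\,d\mu\lesssim\rho^{-c}\log\rho.\]
By the Cauchy--Schwarz inequality, the last term of \eqref{three} is $O(\kappa^{-2}\rho^{-c/2}\log\rho)$. Finally, $\kappa^{10}\gtrsim(\log\rho)^{-9\varepsilon/16}$, and \eqref{goal} follows.
\end{proof}

\end{document}
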